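\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{times,fullpage,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{dthm}[lem]{\sc Theorem}
\newtheorem{prop}[lem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{\sc Definition}
\newtheorem{rmk}[lem]{\sc Remark}

\title{Bargmann-Fock interpolation and the second density of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the hypersurfaces in $\C^n$ that are stably interpolating for a Bargmann-Fock space. Besides satisfying a separation condition, they must be either sparse in every direction or dense in at least two directions. For ordinary interpolation we classify the periodic examples, and show that no general density criterion exists, even for smooth uniformly flat curves.
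\end{abstract}

\maketitle

\section{Introduction}

The interpolating sequences of a Bargmann-Fock space over $\C$ are the uniformly separated sequences of upper density less than one \cite{seip,sw,bo,os}. This article is about the corresponding problem for hypersurfaces in $\C^n$, $n\ge 2$. We write $\cL u=(\di^2u/\di z_j\di\bar z_k)$ for the Levi matrix of $u$.

\begin{defn}
A \emph{Bargmann-Fock weight} is a $C^2$ function $\vp$ on $\C^n$ with $m\le\cL\vp\le M$ for some constants $m,M>0$. For a possibly singular analytic hypersurface $Z\subset\C^n$ we set
\[
\sB(\vp):=\cO(\C^n)\cap L^2(e^{-\vp}dV),\qquad \fB(Z,\vp):=\cO(Z)\cap L^2(Z_{\rm reg},e^{-\vp}dA).
\]
The hypersurface is \emph{interpolating} if restriction defines a surjective map $\sB(\vp)\to\fB(Z,\vp)$.
\end{defn}

Functions in $\cO(Z)$ are by definition locally restrictions of ambient holomorphic functions, and $T$ will denote an entire function generating the ideal of $Z$. Restriction maps $\sB(\vp)$ into $\fB(Z,\vp)$ exactly when $Z$ has \emph{bounded area}, i.e., $\sup_a{\rm Area}(Z\cap B_1(a))<\infty$ \cite{sv}. We therefore assume bounded area throughout. Mollifying $\vp$ changes it by a bounded function, so we also assume that all derivatives of $\cL\vp$ are bounded.

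\medskip
\noindent{\bf Basic Question:} \emph{Which hypersurfaces are interpolating, and how far is the answer a matter of separation and density?}
\medskip

The known sufficient condition involves the upper density
\[
D^+_\vp(Z):=\limsup_{r\to\infty}\ \sup_{a\in\C^n,\,v\ne0}\ \frac{\int_{B_r(a)}\cL\log|T|^2(v,\bar v)}{\int_{B_r(a)}\cL\vp(v,\bar v)}
\]
and uniform flatness, which for smooth $Z$ means that $Z$ has a tubular neighborhood of fixed width.

\begin{dthm}[\cite{osv,pv1}]\label{known}
A uniformly flat hypersurface with $D^+_\vp(Z)<1$ is interpolating.
\end{dthm}

The two hypotheses have had different histories.
\begin{enumerate}
\item[(a)] Uniform flatness is not necessary \cite{pv1}. Pingali and Varolin \cite{pv2} tested its role on the four algebraic hypersurfaces $x^2y^2=1$, $xy^2=1$, $z=xy^2$ and $z=x^2y^2$. The second and third were stated there to be interpolating, but the erratum \cite{mpv} shows that for the Gaussian weight they are not. Graphs of polynomials in one variable are treated in \cite{wz}.
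\item[(b)] The necessity of the density condition was considered plausible by Ortega-Cerd\`a, Schuster and Varolin \cite{osv}, who left it open.
\end{enumerate}

Our main subject is a second family of interpolating hypersurfaces, which are so dense that restriction is also injective. No discrete set is both sampling and interpolating \cite{seip,ghor}, so this family has no counterpart in one variable.

\subsection{Results}

A \emph{limit of translates} of $(Z,\vp)$ is a pair $(Z',\vp')$ in which, for some sequence $a_j$, the divisor $Z'$ is the limit of the currents $[Z-a_j]$ and $\cL\vp'$ is the limit of $\cL\vp(a_j+\cdot)$. We call $Z$ \emph{uniformly reduced} if no such $Z'$ has a multiple component. Uniformly flat hypersurfaces are uniformly reduced.

\begin{defn}
A \emph{blow-down} of $(Z,\vp)$ is a limit, in the sense of distributions,
\[
(\Phi,\Upsilon)=\lim_{j\to\infty}\big(\cL\vp,\ \cL\log|T|^2\big)(a_j+R_j\,\cdot\,),\qquad a_j\in\C^n,\quad R_j\to\infty .
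\]
It is \emph{centered} if $a_j=0$. Both $\Phi$ and $\Upsilon$ are bounded measurable fields of Hermitian matrices. The roots $d_1(z)\ge\dots\ge d_n(z)$ of $\det(\Upsilon(z)-d\,\Phi(z))=0$ are its \emph{principal densities}. The \emph{$k$-th upper and lower densities} of $Z$ are
\[
D_k^+:=\sup\ \operatorname*{ess\,sup}_z d_k(z),\qquad D_k^-:=\inf\ \operatorname*{ess\,inf}_z d_k(z),
\]
where the outer extrema run over all blow-downs.
\end{defn}

One has $D_1^+=D^+_\vp(Z)$, while $D_n^-$ is the lower density defined in \cite{pv2}. Our first theorem solves the stable form of the interpolation problem in every dimension, for arbitrary singularities and arbitrary density.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(a)] $Z$ is \emph{interpolating on balls}: there are $K,C>1$ such that for all $a\in\C^n$ and $R\ge1$, each $f\in\cO(Z\cap B_{KR}(a))$ agrees on $Z\cap B_R(a)$ with some $F\in\cO(B_R(a))$ satisfying
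\[
\int_{B_R(a)}|F|^2e^{-\vp}dV\le C\int_{Z\cap B_{KR}(a)}|f|^2e^{-\vp}dA .
\]
\item[(b)] $Z$ is \emph{stably interpolating}: for every limit of translates $(Z',\vp')$, the divisor $Z'$ is reduced, and is interpolating for all weights whose Levi matrix is uniformly close enough to $\cL\vp'$.
\item[(c)] $Z$ is uniformly reduced, and either $D_1^+<1$ or $D_2^->1$.
\end{enumerate}
If these hold then $Z$ is interpolating, and in the case $D_2^->1$ the restriction map is an isomorphism.
\end{thm}

In particular, the density condition in Theorem \ref{known} is not necessary. The other theorems concern ordinary interpolation. We say that $Z$ has \emph{mean densities} $\bar d_1\ge\dots\ge\bar d_n$ if it has just one centered blow-down, and this blow-down is constant with principal densities $\bar d_k$.

\begin{thm}\label{ordinary}
{\rm (i)} Suppose $D_1^-\le1$ or $D_2^+<1$. Then $Z$ is interpolating if and only if it is uniformly reduced and $D_1^+<1$.

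{\rm (ii)} Suppose $D_1^->1$, and $Z$ is uniformly reduced and has mean densities. Then $Z$ is interpolating if $\bar d_2>1$, and is not interpolating if $\bar d_2<1$.
\end{thm}

\begin{thm}\label{periodic}
Let $\vp=|z|^2$ and let $Z$ be invariant under a lattice of rank $2n$. Then $Z$ is interpolating if and only if either $\bar d_1<1$, or $\bar d_1>1$ and $\bar d_2\ge1$.
\end{thm}

One would like to remove stability from Theorem \ref{main} altogether. The last theorem shows that no criterion of the same kind can do so.

\begin{thm}\label{critical}
Let $n=2$ and $\vp=|z|^2$.

{\rm (i)} There are two smooth uniformly flat curves with the same blow-downs, exactly one of which is interpolating.

{\rm (ii)} Let $\Gamma\subset\C$ be uniformly separated, and let $\Lambda\subset\C$ be a lattice whose cells have area less than $\pi$. Then $(\Gamma\times\C)\cup(\C\times\Lambda)$ is interpolating if and only if $\Gamma$ is a uniqueness set for the classical Bargmann-Fock space over $\C$.
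\end{thm}

\begin{rmk}
Algebraic hypersurfaces have $D_1^+=0$, so they fall under Theorem \ref{ordinary}(i). Translating any of the four examples of \cite{pv2} along the $x$-axis yields the limit $\{y^2=0\}$. Hence none of them is interpolating for any Bargmann-Fock weight, in agreement with \cite{mpv}.\hfill$\diamond$
\end{rmk}

\subsection{Why a second density appears}

The obstruction to extension lies in the first $L^2$ cohomology group of a weight $\psi$ whose Levi matrix looks like $\Phi-\Upsilon$ on large scales. A nondegenerate Hermitian quadratic weight with $q$ negative eigenvalues has cohomology only in degree $q$. One negative eigenvalue is thus an obstruction, while two are not. For periodic $Z$ this is a familiar phenomenon of Lefschetz type. The closest earlier results are L\'arusson's extension theorem on covering spaces \cite{lar} and the $L^2$ forms of the Andreotti-Grauert vanishing theorem \cite{ag,brav}.

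\subsection{Ideas behind the proofs}

The condition $D_1^+<1$ is convex, so averaging $\psi$ turns it into a pointwise curvature bound. Having two negative eigenvalues is not a convex condition when $n\ge3$. Moreover we know it only almost everywhere, and only in the limit, so the Bochner-Kodaira method does not give vanishing. It does show, as in Demailly's holomorphic Morse inequalities \cite{dem}, that a ball of radius $R$ carries only $o(R^{2n})$ cohomology classes. We then show that one nonzero class, moved around by the Heisenberg group, would produce $cR^{2n}$ classes. This step is a quantitative version of Joseph's proof of Bernstein's inequality for the Weyl algebra \cite[Chapter 9]{cou}.

A separate argument, which uses exponential weights in the manner of Combes and Thomas \cite{ct}, shows that sparse and dense regions cannot coexist. The use of limits of translates goes back to Beurling \cite{beur}, and the passage from local to global extension follows \cite{bo,osv,pv1}.

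\section{Background on limits, densities, and local extension}

For a real function $\kappa$, let $L^2_\kappa$ be the space of functions or $(0,q)$-forms that are square integrable against $e^{-\kappa}dV$, the $d\bar z_J$ being orthonormal. Its norm is $\|\cdot\|_\kappa$, and $\sB(\kappa):=\cO(\C^n)\cap L^2_\kappa$. We call $\kappa$ \emph{admissible} if it is smooth and $\cL\kappa$ is bounded together with each of its derivatives. Balls $B_r$ are centered at $0$.

We fix three auxiliary functions. The first is a smooth cutoff $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. The second is a radial mollifier $\theta\ge0$ supported in $B_1$, with dilates $\theta_s=s^{-2n}\theta(\cdot/s)$. The third is $\rho_R(z):=R^2\sigma(|z|^2/R^2)$, where $\sigma$ is smooth and convex, vanishes on $(-\infty,4]$, and has slope $1$ on $[5,\infty)$. With $C$ independent of $R$,
\[
\rho_R=0\ \text{on }B_{2R},\qquad \rho_R\ge\max(0,|z|^2-5R^2),\qquad |d\rho_R|\le C|z|,\qquad 0\le\cL\rho_R\le C .
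\]

\subsection{Normalization and limits of weights}

The following lemma is the QuimBo trick of Berndtsson and Ortega-Cerd\`a \cite{bo}; see \cite{lind,sv} for several variables. The function $g$ can be taken to be a polynomial by Taylor approximation.

\begin{lem}\label{quimbo}
If $\kappa\in C^2(B_{2R}(a))$ and $|\cL\kappa|\le M$, $M>0$, then there is a holomorphic polynomial $g$ with
$|\kappa-2\re g|+R\,|d(\kappa-2\re g)|\le C_nMR^2$ on $B_R(a)$.
\end{lem}

To \emph{normalize} is to replace $\kappa$ by $\kappa-2\re g$ and to multiply all forms by $e^{-g}$. This is an isometry that commutes with $\dbar$. For admissible $\kappa$ it shows that $\kappa*\theta_s-\kappa$ is bounded for each $s$, and that
\begin{equation}\label{submean}
|F(a)|^2e^{-\kappa(a)}\le C_r\int_{B_r(a)}|F|^2e^{-\kappa}dV,\qquad F\in\cO(B_r(a)).
\end{equation}

Let $\kappa$ be admissible. Every sequence $a_j$ has a subsequence along which $\cL\kappa(a_j+\cdot)$ converges locally uniformly to $\cL\kappa'$, for some admissible $\kappa'$. Applying Lemma \ref{quimbo} to the differences, on slowly growing balls, we find normalized translates $\kappa(a_j+\cdot)-2\re g_j$ that converge to $\kappa'$ in $C^1_{\rm loc}$. We call $\kappa'$ a \emph{limit} of $\kappa$.

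A \emph{blow-down} of $\kappa$ is a weak-$*$ limit $\Theta$ in $L^\infty$ of $\cL\kappa(a_j+R_j\cdot)$ with $R_j\to\infty$. By Lemma \ref{quimbo} and the Arzel\`a-Ascoli Theorem, along a subsequence there are normalized translates $\kappa_j$ and a Lipschitz function $\Psi$ on $B_5$ such that
\begin{equation}\label{potential}
\cL\Psi=\Theta\qquad\text{and}\qquad \sup_{B_{5R_j}}\big|\kappa_j-R_j^2\,\Psi(\cdot/R_j)\big|=o(R_j^2).
\end{equation}
A constant blow-down $H$ is a \emph{tangent form}. In this case a further normalization lets us take for $\Psi$ the Hermitian quadratic form $H(z)$.

The set of blow-downs is weak-$*$ compact, and invariant under translations and dilations. So the tangent forms make up a compact set, and, as one sees by dilating at Lebesgue points, \emph{almost every value of a blow-down is a tangent form}. By a diagonal argument, tangent forms of a limit of $\kappa$ are tangent forms of $\kappa$.

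The same remarks apply to the pairs $(\Phi,\Upsilon)$, so the extrema $D_k^\pm$ are attained on constant blow-downs. Since the inequality $\Upsilon\le d\,\Phi$ survives averaging over a ball, it follows that $D_1^+=D_\vp^+(Z)$.

\subsection{The weight attached to a hypersurface}

Set
\[
\lambda:=\log|T|^2*\theta\qquad\text{and}\qquad\psi:=\vp-\lambda .
\]
These weights are admissible because $Z$ has bounded area, and the blow-downs of $\psi$ are the fields $\Phi-\Upsilon$. Consequently
\begin{equation}\label{dictionary}
\begin{aligned}
D_k^->1&\iff\text{every tangent form of $\psi$ has at least $k$ negative eigenvalues},\\
D_k^+<1&\iff\text{every tangent form of $\psi$ has at least $n-k+1$ positive eigenvalues}.
\end{aligned}
\end{equation}
If $\lambda(a_j+\cdot)-2\re g_j\to\lambda'$, then $T_j:=e^{-g_j}T(a_j+\cdot)$ satisfies $\log|T_j|^2\le\log|T_j|^2*\theta\to\lambda'$. A subsequence of $T_j$ therefore converges locally uniformly to some $T'\not\equiv0$. The divisor of $T'$ is the limit of $[Z-a_j]$, and $\lambda'=\log|T'|^2*\theta$.

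\begin{lem}\label{division}
Let holomorphic functions $T_j$ converge locally uniformly to $T'\not\equiv0$ on a domain $\Omega$, and let $X\subset\Omega$ be compact. Then $\sup_X|h|\le C\|T_jh\|_{L^2(\Omega)}$ for all large $j$ and all $h\in\cO(\Omega)$.
\end{lem}

\begin{proof}
Each point of $X$ is the center of a small affine disk in $\Omega$ on whose boundary $T'$ has no zero. Apply the maximum principle to $h$ on the nearby parallel disks, and the sub-mean value property to $T_jh$ on their boundaries.
\end{proof}

Arguing by contradiction along normalized translates, we obtain the second of the estimates
\begin{equation}\label{divide}
|T|^2e^{-\vp}\le e^{-\psi},\qquad |h(a)|^2e^{-\psi(a)}\le C_r\int_{B_r(a)}|Th|^2e^{-\vp}dV\quad\text{for }h\in\cO(B_r(a)).
\end{equation}
The first is the inequality $\log|T|^2\le\lambda$. In particular, the kernel of the restriction map is $T\cdot\sB(\psi)$.

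\subsection{Local and global extension}

\begin{lem}\label{local}
Let $Z$ be uniformly reduced. There are $r\in(0,1)$ and $C>0$ such that for every $a$, each $f\in\cO(Z\cap B_1(a))$ agrees on $Z\cap B_r(a)$ with some $F\in\cO(B_r(a))$ satisfying
$\int_{B_r(a)}|F|^2e^{-\vp}dV\le C\int_{Z\cap B_1(a)}|f|^2e^{-\vp}dA$.
\end{lem}

\begin{proof}
Suppose the assertion fails at $a_j$ with $r=1/j$ and $C=j$. Pass to normalized translates, so that the weights are uniformly bounded on $B_1$ and $T_j\to T'$ with $T'$ reduced. We may assume $T'(0)=0$. In suitable unitary coordinates $(z',z_n)$ there is a polydisk $\Delta'\times\Delta\Subset B_1$ about $0$ such that $T'$ has no zero on $\overline{\Delta'}\times\di\Delta$. For large $j$ the Weierstrass polynomials of the $T_j$ on this polydisk have a fixed degree $d$. Their discriminants $\delta_j(z')$ converge to that of $T'$, which is not identically zero.

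By Cartan's Theorem B and Weierstrass division, $f$ is the restriction of a function $F=\sum_{l<d}c_l(z')z_n^l$ with $c_l\in\cO(\Delta')$. Cramer's rule gives $|\delta_jc_l|^2\le C\sum_\zeta|f(z',\zeta)|^2$, the sum being over the roots of $T_j(z',\cdot)$ in $\Delta$. Projection does not increase area, so $\|\delta_jc_l\|_{L^2(\Delta')}$ is bounded by a constant times the norm of $f$. Lemma \ref{division} now bounds $F$ on a fixed smaller polydisk, uniformly in $j$. This is a contradiction.
\end{proof}

The same argument with $T_j=T$ shows that $\fB(Z,\vp)$ is complete for every $Z$.

Call a weight $\kappa$ \emph{solvable} if every $\dbar$-closed $(0,1)$-form in $L^2_\kappa$ equals $\dbar u$ for some $u\in L^2_\kappa$. Call it \emph{solvable on balls} if there are $K,C$ such that for all $a$ and all $R\ge1$, every closed $(0,1)$-form $\alpha$ on $B_{KR}(a)$ equals $\dbar u$ on $B_R(a)$, where $\int_{B_R(a)}|u|^2e^{-\kappa}\le C\int_{B_{KR}(a)}|\alpha|^2e^{-\kappa}$.

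\begin{prop}\label{transfer}
If $Z$ is interpolating (respectively, interpolating on balls), then $\psi$ is solvable (respectively, solvable on balls). Both converses hold if $Z$ is uniformly reduced.
\end{prop}

\begin{proof}
Let $Z$ be interpolating and let $\alpha\in L^2_\psi$ be closed. By \eqref{divide} and H\"ormander's Theorem, $T\alpha=\dbar v$ with $\|v\|_\vp\le C\|\alpha\|_\psi$. Cover $\C^n$ by unit balls centered at the points $a$ of a lattice. After normalizing $\psi$, solve $\dbar u_a=\alpha$ on $B_2(a)$ with a uniform weighted estimate. The holomorphic functions $v-Tu_a$ agree on $Z$, and by \eqref{submean} they define some $f\in\fB(Z,\vp)$. If $F\in\sB(\vp)$ extends $f$, then
\[
u:=\frac{v-F}{T}=u_a+\frac{v-Tu_a-F}{T}
\]
solves $\dbar u=\alpha$, because the last quotient is holomorphic. By \eqref{divide}, $u\in L^2_\psi$.

Conversely, let $Z$ be uniformly reduced and $\psi$ solvable, and take $f\in\fB(Z,\vp)$. Let $F_a\in\cO(B_r(a))$ be the extensions from Lemma \ref{local}, with $a$ in a fine lattice. Let $\chi_a$ be a partition of unity with uniformly bounded gradients, subordinate to the balls $B_{r/3}(a)$. The smooth closed form $\alpha:=T^{-1}\dbar\sum\chi_aF_a$ equals $\sum_aT^{-1}(F_a-F_b)\dbar\chi_a$ on $B_{r/3}(b)$, so it lies in $L^2_\psi$ by \eqref{divide}. If $\alpha=\dbar u$ with $u\in L^2_\psi$, then $\sum\chi_aF_a-Tu\in\sB(\vp)$ extends $f$.

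Both arguments work on balls with uniform constants. The radii lose a bounded amount, which is absorbed by increasing $K$.
\end{proof}

\begin{prop}\label{reduced}
If $Z$ is interpolating on balls, or if $Z$ is interpolating and $D_1^+<1$, then $Z$ is uniformly reduced.
\end{prop}

\begin{proof}
Otherwise there are normalized translates $\vp_j\to\vp'$ and $T_j\to T'$, and an entire function $g$ with $g(0)=0$ whose square divides $T'$. Put $Z_j=\{T_j=0\}$. Consider $G=kT'/g$, where $k$ is entire and $k(0)\ne0$. It vanishes on the set $\{T'=0\}$, so $\sup_{Z_j\cap B_R}|G|\to0$ for each $R$.

It suffices to find, for some $k$, holomorphic functions $G_j\to G$ and $F_j\to0$ on $B_1$ with $F_j=G_j$ on $Z_j\cap B_1$. Indeed, Lemma \ref{division} then bounds $(G_j-F_j)/T_j$ near $0$, and so $G/T'=k/g$ is holomorphic at $0$, which is absurd. If $Z$ is interpolating on balls we may take $k=1$ and $G_j=G$.

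In the other case, the blow-downs of $\psi'=\vp'-\lambda'$ are uniformly positive definite. Hence $\cL(\psi'*\theta_s)\ge\ve>0$ for large $s$. The admissible weight $\kappa=\psi'+\log|g|^2*\theta$ then has $\cL(\kappa*\theta_s)\ge\ve$, so H\"ormander's Theorem provides $k\in\sB(\kappa)$ with $k(0)\ne0$. For this $k$ we have $G\in\sB(\vp')$. Let $R_j\to\infty$ slowly, and correct $\chi(\cdot/R_j)G$ by H\"ormander's Theorem for $\vp_j$. We obtain entire functions $G_j$ with $G_je^{-\vp_j/2}\to Ge^{-\vp'/2}$ in $L^2$. Their norms in $\fB(Z_j,\vp_j)$ tend to zero: use uniform convergence on $B_R$, and \eqref{submean} outside $B_R$. The Open Mapping Theorem for $Z$ now supplies the $F_j$.
\end{proof}

\section{The basic estimate}

In this section $\kappa$ is admissible, and $Q_\kappa(\alpha):=\|\dbar\alpha\|_\kappa^2+\|\dbar^*_\kappa\alpha\|^2_\kappa$. We say that $\kappa$ satisfies $(E_q)$ if
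\begin{equation}\tag{$E_q$}
\|\alpha\|_\kappa^2\le C\,Q_\kappa(\alpha)\quad\text{for all test forms $\alpha$ of type $(0,q)$.}
\end{equation}
Since the Euclidean metric is complete, test forms are dense for the graph norms of $\dbar$, $\dbar^*_\kappa$ and $Q_\kappa$. By \cite[\S1.1]{hor}, $(E_q)$ holds if and only if every closed $(0,q)$-form in $L^2_\kappa$ is exact in $L^2_\kappa$ (is zero, when $q=0$) and the image under $\dbar$ of the $(0,q)$-forms is closed. In this case minimal solutions for data of degree $q$ or $q+1$ satisfy $\|u\|^2_\kappa\le C\|\dbar u\|^2_\kappa$.

For forms $\alpha,\beta$ of types $(0,q)$ and $(0,n-q)$, let $[\alpha,\beta]$ be the integral of the coefficient of $d\bar z_1\wedge\dots\wedge d\bar z_n$ in $\alpha\wedge\beta$. The formula $[\alpha,\beta]=\langle\alpha,\beta^\sharp\rangle_\kappa$ defines a conjugate-linear isometry $\sharp$ of $L^2_{-\kappa}$ onto $L^2_\kappa$, which exchanges $\dbar$ and $\dbar^*$ up to sign. Hence $(E_q)$ for $\kappa$ is equivalent to $(E_{n-q})$ for $-\kappa$.

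We also use localization. If $\sum\chi_i^2=1$ is a standard partition subordinate to balls of radius $\ell$, then the cross terms cancel because $\sum\chi_id\chi_i=0$, and
\begin{equation}\label{ims}
\sum_iQ_\kappa(\chi_i\alpha)\le Q_\kappa(\alpha)+C_n\ell^{-2}\|\alpha\|_\kappa^2 .
\end{equation}

\begin{lem}\label{stable}
If $\kappa$ satisfies $(E_q)$, there is $\ve_o>0$ such that the weights $\kappa+\rho$, with $\rho$ smooth and $|\cL\rho|\le\ve_o$, satisfy $(E_q)$ with a common constant.
\end{lem}

\begin{proof}
If $\ve_o$ is small in terms of $\ell$, then on each ball of radius $\ell$ we can normalize $\rho$ to be as small as we like in $C^1$. This gives $(E_q)$ for $\kappa+\rho$ on forms supported in such a ball, with a constant independent of $\ell$. Take $\ell$ large and apply \eqref{ims}.
\end{proof}

\begin{lem}\label{rank}
Suppose $Q_\kappa\ge c\|\cdot\|_\kappa^2$, $c>0$, on a subspace of codimension at most $d$ of the test $(0,q)$-forms. Then there is an orthogonal projection $\Pi$ of rank at most $d$ such that
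\[
\big|[\alpha,\beta]-\langle\Pi\alpha,\Pi\beta^\sharp\rangle_\kappa\big|\le c^{-1/2}\big(\|\dbar\alpha\|_\kappa\|\beta\|_{-\kappa}+\|\alpha\|_\kappa\|\dbar\beta\|_{-\kappa}\big)
\]
whenever the four norms are finite.
\end{lem}

\begin{proof}
Let $\Pi$ be the spectral projection for $[0,c)$ of the Laplacian defined by $Q_\kappa$. Its rank is at most $d$ by the min-max principle, and it commutes with the orthogonal projection onto $\ker\dbar$. Split $\alpha=\alpha'+\alpha''$ and $\beta^\sharp=\gamma'+\gamma''$ according to $\ker\dbar\oplus(\ker\dbar)^\perp$. The difference to be estimated is
\[
\langle(1-\Pi)\alpha'',\gamma''\rangle_\kappa+\langle\alpha',(1-\Pi)\gamma'\rangle_\kappa .
\]
It remains to note that $c\|(1-\Pi)\alpha''\|_\kappa^2\le Q_\kappa(\alpha'')=\|\dbar\alpha\|_\kappa^2$ and $c\|(1-\Pi)\gamma'\|_\kappa^2\le Q_\kappa(\gamma')=\|\dbar\beta\|^2_{-\kappa}$.
\end{proof}

\begin{lem}\label{signature}
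If $\kappa$ satisfies $(E_q)$, then each tangent form of $\kappa$ has at least $q+1$ negative eigenvalues or at least $n-q+1$ positive eigenvalues.
\end{lem}

\begin{proof}
Otherwise, in suitable unitary coordinates, some tangent form is $H(z)=\sum\mu_k|z_k|^2$ with $\mu_k\le0$ for $k\le q$ and $\mu_k\ge0$ for $k>q$. By Lemma \ref{stable} we may add a small Hermitian form to $\kappa$ and assume that these inequalities are strict. Take $\kappa_j$ and $R=R_j$ as in \eqref{potential}, and set
\[
\alpha=\chi(z/R)e^{\sum_{k\le q}\mu_k|z_k|^2}d\bar z_1\wedge\dots\wedge d\bar z_q,\qquad
\beta=\chi(z/R)e^{-\sum_{k>q}\mu_k|z_k|^2}d\bar z_{q+1}\wedge\dots\wedge d\bar z_n .
\]
These forms are closed on $B_{R/2}$, and $|\alpha|^2e^{-H}=|\beta|^2e^{H}\le e^{-\sum|\mu_k||z_k|^2}$. Lemma \ref{rank} for $\kappa_j$, with $d=0$, gives $|[\alpha,\beta]|\le e^{-cR^2+o(R^2)}$ for some $c>0$. But $[\alpha,\beta]$ tends to $\int e^{-\sum|\mu_k||z_k|^2}dV>0$.
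\end{proof}

Put $w(z)=(1+|z|^2)^{-n-1}$. A form $\alpha$ is \emph{tempered} for $\kappa$ if $\int w|\alpha|^2e^{-\kappa}dV<\infty$, and \emph{harmonic} if $\dbar\alpha=0$ and $\dbar^*_\kappa\alpha=0$ in the sense of distributions.

\begin{lem}\label{harmonic}
If $\kappa$ fails $(E_q)$, then some limit of $\kappa$ has a nonzero tempered harmonic $(0,q)$-form.
\end{lem}

\begin{proof}
Take nonzero test forms with $jQ_\kappa(\alpha_j)\le\|\alpha_j\|_\kappa^2$. For a dimensional constant $C$, the inequality
\[
\int w(z-a)\big(|\alpha_j|^2+j|\dbar\alpha_j|^2+j|\dbar_\kappa^*\alpha_j|^2\big)e^{-\kappa}dV<C\int_{B_1(a)}|\alpha_j|^2e^{-\kappa}dV
\]
holds after integration in $a$, and hence at some point $a_j$. Scale $\alpha_j$ so that the last integral is $1$, translate $a_j$ to $0$, and normalize the weights so that they converge in $C^1_{\rm loc}$. Since $\dbar+\dbar^*$ is elliptic, the forms are bounded in $W^{1,2}_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to the required form.
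\end{proof}

\section{A vanishing theorem}

The goal of this section is the following result. It makes no assumption on the signature of $\cL\kappa$ at any individual point.

\begin{dthm}\label{vanishing}
Let $\kappa$ be admissible. If every tangent form has at least $q+1$ negative eigenvalues, or if every tangent form has at least $n-q+1$ positive eigenvalues, then $\kappa$ satisfies $(E_q)$.
\end{dthm}

Most of the proof uses only the following hypothesis.
\begin{enumerate}
\item[$(*)$] For some $\ve>0$, some centered blow-down of $\kappa$ has at least $q+1$ eigenvalues $\le-\ve$ almost everywhere.
\end{enumerate}
Assume $(*)$. Let $R$ run through the corresponding sequence of scales, and take $\kappa_R=\kappa-2\re g_R$ and $\Psi$ as in \eqref{potential}.

\subsection{Few low-energy forms}

Choose a cutoff $\chi_1$ that is supported in $B_4$ and equals $1$ on $B_3$. Replace $\Psi$ by $\chi_1\Psi-A\rho_1$, where $A$ is a large constant. The new $\Psi$ is defined on $\C^n$ and is unchanged on $B_2$. Its Levi matrix is bounded, equals $-A\cdot{\rm Id}$ outside $B_4$, and has at least $q+1$ eigenvalues $\le-\ve$ almost everywhere.

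For $0<s<1$ put $\Psi_s=\Psi*\theta_s$. Let $X_s$ be the compact set on which $\cL\Psi_s$ has fewer than $q+1$ eigenvalues $<-\ve/2$. Since $\cL\Psi_s\to\cL\Psi$ almost everywhere, the volume $|X_s|$ tends to $0$ with $s$. Finally put
\[
\omega(z):=R^2\,\Psi_s(z/R).
\]
This weight is admissible, and $\cL\omega$ is bounded independently of $s$ and $R$.

\begin{lem}\label{morse}
There is a constant $C_1$ such that, for each $s$ and all sufficiently large $R$, we have $Q_\omega\ge\frac{\ve}{16}\|\cdot\|^2_\omega$ on a subspace of the test $(0,q)$-forms of codimension at most $C_1(|X_s|+s)R^{2n}$.
\end{lem}

\begin{proof}
Let $\dbar_k=\di/\di\bar z_k$ and $\delta_k=\di/\di z_k-\di\omega/\di z_k$ act on coefficients. In any unitary coordinates, integration by parts gives
\begin{equation}\label{bochner}
Q_\omega(\alpha)=\sum_k\|\dbar_k\alpha\|_\omega^2+\langle\cL\omega\cdot\alpha,\alpha\rangle_\omega,\qquad
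\|\delta_k\alpha\|_\omega^2=\|\dbar_k\alpha\|_\omega^2+\langle\omega_{k\bar k}\alpha,\alpha\rangle_\omega .
\end{equation}
Here a matrix with eigenvalues $\mu_1\le\dots\le\mu_n$ acts on $(0,q)$-forms with least eigenvalue $\mu_1+\dots+\mu_q$.

Suppose $\alpha$ is supported in a ball of radius $\sqrt R$ whose center is not in $RX_s$. On this ball $\cL\omega$ varies by $o(1)$ as $R\to\infty$. Diagonalize it at the center, and use the second identity for $k\le q+1$. We get
\[
Q_\omega(\alpha)\ge(-\mu_{q+1}-o(1))\|\alpha\|_\omega^2\ge\tfrac\ve3\|\alpha\|_\omega^2 .
\]
Let $Y$ be the union of the unit lattice cubes within distance $\sqrt R$ of $RX_s$. As $X_s$ is compact, there are at most $(|X_s|+s)R^{2n}$ such cubes for large $R$. By \eqref{ims}, every test form satisfies
\begin{equation}\label{offY}
\tfrac\ve4\|\alpha\|_\omega^2\le Q_\omega(\alpha)+\tfrac\ve3\int_Y|\alpha|^2e^{-\omega}dV .
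\end{equation}

Fix $\tau>0$ and normalize $\omega$ on one cube; the operators $\dbar_k$ and $\delta_k$ are compatible with normalization. By Rellich's Theorem, once $\alpha$ is subjected to $C(\tau)$ linear conditions,
\[
\int_{\rm cube}|\alpha|^2e^{-\omega}\le\tau\int_{\rm cube}\Big(|\alpha|^2+\sum_k|\dbar_k\alpha|^2+\sum_k|\delta_k\alpha|^2\Big)e^{-\omega}.
\]
Impose these conditions on all cubes of $Y$. By \eqref{bochner}, $\int_Y|\alpha|^2e^{-\omega}\le C\tau(Q_\omega(\alpha)+\|\alpha\|_\omega^2)$. Neither $C$ nor $C(\tau)$ depends on $s$ or $R$. For small $\tau$, \eqref{offY} gives the lemma.
\end{proof}

\subsection{One class would generate many}

\begin{prop}\label{pairing}
Assume $(*)$ and let $\delta>0$. If $\alpha\in L^2_{\kappa-\delta|z|^2}$ and $\beta\in L^2_{-\kappa-\delta|z|^2}$ are $\dbar$-closed forms of types $(0,q)$ and $(0,n-q)$, then $[\alpha,\beta]=0$.
\end{prop}

\begin{proof}
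Put $\alpha_R=\chi(z/R)e^{-g_R}\alpha$ and $\beta_R=\chi(z/R)e^{g_R}\beta$. Then $[\alpha_R,\beta_R]\to[\alpha,\beta]$, and
\begin{equation}\label{cut}
\|\alpha_R\|_{\kappa_R}+\|\beta_R\|_{-\kappa_R}\le C,\qquad \|\dbar\alpha_R\|_{\kappa_R}+\|\dbar\beta_R\|_{-\kappa_R}\le Ce^{-\delta R^2/8}.
\end{equation}

\smallskip\noindent{\bf Step 1: (The Heisenberg operators)}
For small $t>0$ let $N=\lfloor t^2R^2\rfloor$, $h=\sqrt{2\pi/N}$ and $I=\{0,\dots,N-1\}^{2n}$. For $x=(x',x'')\in{\mathbb Z}^n\times{\mathbb Z}^n$ define
\[
(W_x\gamma)(z):=e^{ih\,x''\cdot z}\,\gamma(z+hx').
\]
These operators commute with $\dbar$. Up to unimodular constants, $W_xW_y$ equals $W_{x+y}$, and the transpose $W_x^{\top}$ with respect to $[\cdot,\cdot]$ equals $W_{(-x',x'')}$. Moreover
\[
W_y^{-1}W_xW_y=e^{2\pi i(x'\cdot y''-x''\cdot y')/N}\,W_x .
\]
Let $U=\sum_{x\in I}c_xW_x$. Orthogonality of characters gives $N^{-2n}\sum_{y\in I}W_y^{-1}W_x^{-1}UW_y=c_x\,{\rm Id}$ for $x\in I$. So if we set $\alpha_y=W_y\alpha_R$ and $\beta_{x,y}=(W_y^{-1}W_x^{-1})^{\top}\beta_R$, then
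\begin{equation}\label{invert}
c_x\,[\alpha_R,\beta_R]=N^{-2n}\sum_{y\in I}[U\alpha_y,\beta_{x,y}].
\end{equation}

\smallskip\noindent{\bf Step 2: (Choice of $t$ and $s$)}
Let $W$ and $W'$ be products of at most three operators $W_x^{\pm1}$, $x\in I$, or transposes of such products. Each translates by $O(tR)$, and multiplies by a function of modulus $e^{O(tR^2)}$ on $B_{2R}$. In particular $W\alpha_R$ and $W'\beta_R$ are supported in $B_{2R}$. Suppose $s\le t$ and $R$ is large. Since $\Psi$ is Lipschitz on $B_3$, \eqref{potential} gives $|\omega(z)-\kappa_R(\tilde z)|=O(tR^2)$ for $z,\tilde z\in B_{2R}$ at distance $O(tR)$.

Thus \eqref{cut} holds for $W\alpha_R$ and $W'\beta_R$, with $\omega$ in place of $\kappa_R$, at the cost of a factor $e^{C_2tR^2}$. Here $C_2$ is independent of $s$, $t$ and $R$. Fix $t$ so small that $2C_2t<\delta/8-\delta/10$. Then fix $s\le t$ with $C_1(|X_s|+s)<t^{2n}/2$. For large $R$, Lemmas \ref{morse} and \ref{rank} give a projection $\Pi$ of rank $d<N^n$ such that, for all $W,W'$ as above,
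\begin{equation}\label{lowrank}
\big|[W\alpha_R,W'\beta_R]-\langle\Pi W\alpha_R,\Pi(W'\beta_R)^\sharp\rangle_\omega\big|\le e^{-\delta R^2/10}.
\end{equation}

\smallskip\noindent{\bf Step 3: (Counting dimensions)}
For $u\in\C^I$ and $v\in\C^{I\times I}$ write $\alpha(u)=\sum u_y\alpha_y$ and $\beta(v)=\sum v_{x,y}\beta_{x,y}$. The subspaces
\[
V_1=\{u\ ;\ \Pi\alpha(u)=0\},\qquad V_2=\{v\ ;\ \Pi\beta(v)^\sharp=0\}
\]
have codimension at most $d$. The bilinear form
\[
b(u,v):=[U\alpha(u),\beta(v)]=[\alpha(u),U^{\top}\beta(v)]
\]
depends linearly on the $N^{2n}>d^2$ coefficients $c_x$. We can therefore choose these so that $\max|c_x|=1$ and $b$ vanishes on $V_1^\perp\times V_2^\perp$.

If $v\in V_2$, expand the first expression for $b$ and apply \eqref{lowrank} to each of its $N^{8n}$ terms. If $u\in V_1$, do the same with the second expression. In both cases the terms involving $\Pi$ sum to zero, so $|b(u,v)|\le N^{8n}e^{-\delta R^2/10}|u||v|$. By orthogonal decomposition, twice this bound holds for all $u$ and $v$. Now \eqref{invert}, at an index with $|c_x|=1$, gives
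\[
|[\alpha_R,\beta_R]|\le2N^{8n}e^{-\delta R^2/10}\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Removing the Gaussian loss}

\begin{prop}\label{exact}
Assume $(*)$ and, if $q\ge1$, assume that $\kappa$ satisfies $(E_{q-1})$. Then every closed $(0,q)$-form in $L^2_\kappa$ is exact in $L^2_\kappa$, and every tempered harmonic $(0,q)$-form is zero.
\end{prop}

\begin{proof}
Let $\alpha$ be closed and tempered. Fix a small $\delta\in(0,\ve/2)$. For $R\ge1$ and small $\eta\ge0$ put $\rho=\eta\sqrt{1+|z|^2}+3\delta\rho_R$. We have $\alpha\in L^2_{\kappa+\delta|z|^2}$ and $L^2_{-\kappa-\rho}\subset L^2_{-\kappa-3\delta|z|^2}$. So Proposition \ref{pairing}, applied to the weight $\kappa+2\delta|z|^2$, shows that $[\alpha,\beta]=0$ for all closed $\beta\in L^2_{-\kappa-\rho}$. Equivalently, $\alpha$ is orthogonal to $\ker\dbar^*_{\kappa+\rho}$. If $q=0$ this means $\alpha=0$.

If $q\ge1$ it means that $\alpha$ lies in the closure of the range of $\dbar$ in $L^2_{\kappa+\rho}$. By Lemma \ref{stable}, $\kappa+\rho$ satisfies $(E_{q-1})$ with a constant independent of $R$ and $\eta$. Therefore
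\[
\alpha=\dbar u,\qquad\|u\|_{\kappa+\rho}\le C\|\alpha\|_{\kappa+\rho}.
\]
If $\alpha\in L^2_\kappa$, take $\eta=0$ and pass to a weak limit as $R\to\infty$. This gives a solution in $L^2_\kappa$.

If $\alpha$ is harmonic, take $\eta>0$. Then $|\dbar^*_{\kappa+\rho}\alpha|\le|d\rho||\alpha|$ and $\|\alpha\|_{\kappa+\rho}^2=\langle u,\dbar^*_{\kappa+\rho}\alpha\rangle_{\kappa+\rho}$, so
\begin{equation}\label{liouville}
\|\alpha\|_{\kappa+\rho}\le C\,\big\||d\rho|\,\alpha\big\|_{\kappa+\rho}.
\end{equation}
By dominated convergence as $R\to\infty$, this also holds for $\rho=\eta\sqrt{1+|z|^2}$, which has $|d\rho|\le\eta$. For $\eta<1/C$ it forces $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
The two cases are exchanged by $\sharp$, so we treat the first, by induction on $q$. Every limit $\kappa'$ of $\kappa$ inherits the hypothesis. It satisfies $(*)$, because its tangent forms make up a compact set that contains almost every value of every blow-down. If $q\ge1$ it satisfies $(E_{q-1})$ by induction. Proposition \ref{exact} shows that $\kappa'$ has no nonzero tempered harmonic $(0,q)$-form. Lemma \ref{harmonic} now gives $(E_q)$ for $\kappa$.
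\end{proof}

\section{A dichotomy for solvable weights}

Let $\kappa$ be admissible and solvable. Then $\dbar$ has closed range on functions, so for some $C_o$
\begin{equation}\label{dist}
{\rm dist}_\kappa(f,\sB(\kappa))\le C_o\|\dbar f\|_\kappa,\qquad f\in L^2_\kappa .
\end{equation}

\begin{lem}\label{lipschitz}
Let $\eta_o=1/(4C_o)$. If $\rho$ is $\eta_o$-Lipschitz, then \eqref{dist} holds for $\kappa+\rho$ with the constant $2C_o$.
\end{lem}

\begin{proof}
First let $\rho$ be bounded. For $0\le t\le1$ let $P_t$ be the orthogonal projection of $L^2_\kappa$ onto $e^{-t\rho/2}\sB(\kappa)$; it is norm continuous in $t$. Functions $g$ in its range satisfy $|\dbar g|\le\eta_o|g|$, so $\|(1-P_0)P_t\|\le\frac14$ by \eqref{dist}. For orthogonal projections, $\|P_0-P_t\|$ equals either $\|(1-P_0)P_t\|$ or $1$ \cite[Theorem I.6.34]{kato}. By continuity, $\|P_0-P_1\|\le\frac14$.

Let $F$ be the entire function nearest to $f$ in $L^2_{\kappa+\rho}$, and let $g=e^{-\rho/2}(f-F)$. Then $P_1g=0$, and so
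\[
\|g\|_\kappa\le\|P_0g\|_\kappa+C_o\|\dbar g\|_\kappa\le\tfrac12\|g\|_\kappa+C_o\|\dbar f\|_{\kappa+\rho}.
\]
This is the claim. For general $\rho$ it suffices, by density, to treat compactly supported $f$. For these, truncate $\rho$ and use Montel's Theorem and Fatou's Lemma.
\end{proof}

\begin{prop}\label{dichotomy}
Either $\kappa$ satisfies $(E_0)$, or all its tangent forms are positive definite.
\end{prop}

\begin{proof}
If $\sB(\kappa)=0$ then \eqref{dist} is $(E_0)$, so assume $\sB(\kappa)\ne0$. Write $|F|_\kappa=|F|e^{-\kappa/2}$. For a large constant $\ell$, let $X$ be the set of points $a$ at which some entire function satisfies
\[
|F|_\kappa(a)>\tfrac12\sup_{B_\ell(a)}|F|_\kappa .
\]
This set is not empty, since $|F|_\kappa$ is bounded for $F\in\sB(\kappa)$.

\smallskip\noindent{\bf Step 1: (Peak functions)}
Let $a\in X$, and scale $F$ so that $|F|_\kappa(a)=1$. Let $f$ be the product of $F$ with a standard cutoff that is supported in $B_\ell(a)$ and equals $1$ on $B_{\ell-1}(a)$. Lemma \ref{lipschitz}, with $\rho=-\eta_o\big||z-a|-\ell\big|$, gives an entire function $F_a$ with $\|f-F_a\|^2_{\kappa+\rho}\le C\ell^{2n}$. By \eqref{submean}, $|f-F_a|^2_\kappa(a)\le C\ell^{2n}e^{-\eta_o\ell}$. Fix $\ell$ so that this is at most $\frac14$. Then, uniformly in $a\in X$,
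\begin{equation}\label{peak}
|F_a|_\kappa(a)\ge\tfrac12\qquad\text{and}\qquad|F_a|^2_\kappa(z)\le Ce^{-\eta_o|z-a|}.
\end{equation}

\smallskip\noindent{\bf Step 2: (The distance to $X$ is bounded)}
Otherwise there are balls disjoint from $X$, with radii tending to infinity, and points $a_j\in X$ whose distances to these balls tend to zero. Translate $a_j$ to $0$ and pass to a limit $\kappa'$. By \eqref{peak} there is an entire $F\not\equiv0$ with $|F|_{\kappa'}$ bounded. The balls converge to a half-space, say $\{\re z_1>0\}$. At each point $z$ of it, every entire $G$ satisfies $|G|_{\kappa'}(z)\le\frac12\sup_{B_\ell(z)}|G|_{\kappa'}$. Iterating, we get
\[
|G|_{\kappa'}(z)\le2^{-\re z_1/\ell}\sup_{\C^n}|G|_{\kappa'},
\]
and this is trivially true for $\re z_1\le0$ as well. So multiplication by $2^{z_1/\ell}$ does not increase $\sup|G|_{\kappa'}$. Applying it repeatedly to $F$ shows that $F$ vanishes on the half-space, a contradiction.

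\smallskip\noindent{\bf Step 3: (Positivity)}
Given $b\in\C^n$, choose $a\in X$ at bounded distance from $b$. The plurisubharmonic function $u=\log|F_a|^2*\theta$ satisfies $u\le\kappa-\eta_o|z-b|+C$ by \eqref{peak}. It also satisfies $u(b)\ge\kappa(b)-C$, because the normalized translates of the $F_a$ form a normal family none of whose limits vanishes identically. Fix $s$ with $\eta_os\ge2C+1$. For a unit vector $v$, Jensen's formula and the sub-mean value property of $u$ give
\[
\frac2\pi\int_{|\zeta|<s}\log\frac{s}{|\zeta|}\ \cL\kappa(b+\zeta v)(v,\bar v)\,dA(\zeta)=\frac1{2\pi}\int_0^{2\pi}\kappa(b+se^{it}v)\,dt-\kappa(b)\ge1 .
\]
As a function of $b$, the left side is the convolution of $\cL\kappa(v,\bar v)$ with a fixed compactly supported measure of mass $s^2$. Hence every blow-down satisfies $\Theta(v,\bar v)\ge s^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We show that each of (a), (b) and (c) is equivalent to
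\begin{enumerate}
\item[(d)] $Z$ is uniformly reduced and $\psi$ satisfies $(E_1)$.
\end{enumerate}

\subsection{The density condition}

By \eqref{dictionary} and Theorem \ref{vanishing}, (c) implies (d). Conversely, (d) makes $\psi$ solvable, so by Proposition \ref{dichotomy} either $D_1^+<1$ or $\psi$ satisfies $(E_0)$. In the latter case Lemma \ref{signature} with $q=0$ gives each tangent form a negative eigenvalue. The same lemma with $q=1$ then gives it two, and so $D_2^->1$.

By Proposition \ref{transfer}, (d) implies that $Z$ is interpolating. If $D_2^->1$ then Theorem \ref{vanishing} also gives $(E_0)$, so the kernel $T\cdot\sB(\psi)$ of the restriction map is zero.

\subsection{Interpolation on balls}

Assume (d), and let $\alpha$ be a closed $(0,1)$-form on $B_{KR}(a)$ of weighted norm $1$, where $K>2$. Put $\rho=\delta\rho_R(\cdot-a)$, with $\delta>0$ so small that Lemma \ref{stable} applies. Decompose
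\[
\chi\big(\tfrac{z-a}{KR}\big)\,\alpha=\dbar u_1+\gamma\qquad\text{in }L^2_{\psi+\rho},
\]
with $\gamma\perp\ker\dbar$ and $u_1$ minimal. By $(E_1)$,
\[
\|u_1\|^2_{\psi+\rho}\le C,\qquad\|\gamma\|^2_{\psi+\rho}\le C\|\dbar\gamma\|^2_{\psi+\rho}\le Ce^{-\delta(K^2/4-5)R^2}.
\]
On $B_R(a)$ we have $\rho=0$ and $\dbar\gamma=0$. Normalize $\psi$ there and solve $\dbar u_2=\gamma$ with the unweighted $L^2$ estimate. In the weighted norm this loses a factor $e^{C'R^2}$, with $C'$ independent of $K$. For large $K$, the function $u_1+u_2$ therefore solves $\dbar u=\alpha$ on $B_R(a)$ with a uniform bound. Proposition \ref{transfer} gives (a).

Assume (a). By Propositions \ref{reduced} and \ref{transfer}, $Z$ is uniformly reduced and $\psi$ is solvable on balls. Every limit $\psi'$ is then solvable on balls, because normalized translates of $\psi$ converge to it uniformly on each ball. Let $\alpha$ be a tempered harmonic $(0,1)$-form for $\psi'$, and put $m(R)=\int_{B_R}|\alpha|^2e^{-\psi'}dV$. Solving $\dbar u=\alpha$ on $B_R$, we find
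\[
m(R/2)\le\langle\dbar u,\chi(\cdot/R)\alpha\rangle_{\psi'}=\langle u,\dbar^*_{\psi'}(\chi(\cdot/R)\alpha)\rangle_{\psi'}\le CR^{-1}m(KR).
\]
Since $m$ grows at most polynomially, iteration gives $m(R)\to0$ as $R\to\infty$. Thus $\alpha=0$, and Lemma \ref{harmonic} gives (d).

\subsection{Stable interpolation}

Both parts of (d) pass to limits of translates, and $(E_1)$ survives small changes of the Levi matrix by Lemma \ref{stable}. So (d) implies (b) by Proposition \ref{transfer}.

Assume (b), so that $Z$ is uniformly reduced. Let $\psi'$ be a limit of $\psi$, and let $\rho=\eta\sqrt{1+|z|^2}$ with $\eta>0$ small. By Proposition \ref{transfer}, both $\psi'$ and $\psi'+\rho$ are solvable. A tempered harmonic $(0,1)$-form $\alpha$ for $\psi'$ is therefore exact in $L^2_{\psi'+\rho}$. By Lemma \ref{lipschitz}, its minimal primitive has norm at most $C\|\alpha\|_{\psi'+\rho}$, with $C$ independent of $\eta$. Hence \eqref{liouville} holds, and $\alpha=0$ once $\eta<1/C$. Lemma \ref{harmonic} gives (d).\qed

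\section{Proof of Theorem \ref{ordinary}}

\begin{lem}\label{indexone}
An admissible weight all of whose tangent forms have one negative and $n-1$ positive eigenvalues is not solvable.
\end{lem}

\begin{proof}
Theorem \ref{vanishing} gives $(E_2)$, so the image under $\dbar$ of the $(0,1)$-forms is closed. If the weight were solvable it would thus satisfy $(E_1)$, contrary to Lemma \ref{signature}.
\end{proof}

\subsection{Proof of (i)}

Sufficiency is part of Theorem \ref{main}. Conversely, let $Z$ be interpolating, so that $\psi$ is solvable. Suppose $D_1^+\ge1$. Proposition \ref{dichotomy} gives $(E_0)$, and Lemma \ref{signature} gives $D_1^->1$. The hypothesis then says that $D_2^+<1$, which contradicts Lemma \ref{indexone}. Hence $D_1^+<1$, and $Z$ is uniformly reduced by Proposition \ref{reduced}.

\subsection{Proof of (ii)}

By Theorem \ref{vanishing}, $\psi$ satisfies $(E_0)$. Let $H$ be its centered blow-down. If $\bar d_2>1$, then $(*)$ holds with $q=1$. So $\psi$ is solvable by Proposition \ref{exact}, and $Z$ is interpolating.

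Suppose $\bar d_2<1$. Then $H$ has one negative and $n-1$ positive eigenvalues. We claim that for every $\delta>0$ there is an admissible weight $\tilde\psi$ with
\begin{equation}\label{compare}
|\cL\tilde\psi-H|\le\delta\qquad\text{and}\qquad|\tilde\psi-\psi|\le\delta|z|^2+C .
\end{equation}
Put $v=\psi-H(z)$ and $r(z)=(r_o^2+|z|^2)^{1/2}$, and for $0<s<1$ define
\[
\tilde v(z)=\int v(\zeta)\,\theta_{s\,r(z)}(\zeta-z)\,dV(\zeta).
\]
This operation fixes pluriharmonic functions, so Lemma \ref{quimbo} gives $|\tilde v-v|\le Cs^2r^2$. By \eqref{potential}, $v$ is within $o(r^2)$ of a pluriharmonic function on $B_{5r}$ as $r\to\infty$. Differentiating the kernel therefore shows that $\tilde v$ is admissible, and that for fixed $s$ we have $\sup|\cL\tilde v|\to0$ as $r_o\to\infty$. Taking $s$ small and then $r_o$ large, we get \eqref{compare} with $\tilde\psi=H(z)+\tilde v$.

Let $\kappa=\tilde\psi-\delta|z|^2$ with $\delta$ small, so that $L^2_\kappa\subset L^2_\psi\subset L^2_{\kappa+2\delta|z|^2}$. By Lemma \ref{indexone}, some closed $(0,1)$-form $\alpha\in L^2_\kappa$ is not exact in $L^2_\kappa$. Suppose $\alpha=\dbar u$ with $u\in L^2_\psi$. Then $u\in L^2_{\kappa+2\delta\rho_R}$ for every $R$. The weight $H(z)$ satisfies $(E_0)$, so by Lemma \ref{stable} the weights $\kappa+2\delta\rho_R$ satisfy it with a common constant. Thus $\|u\|_{\kappa+2\delta\rho_R}\le C\|\alpha\|_\kappa$. Letting $R\to\infty$ gives $u\in L^2_\kappa$, a contradiction. Hence $\psi$ is not solvable, and $Z$ is not interpolating.\qed

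\section{Proofs of Theorems \ref{periodic} and \ref{critical}}

\subsection{Split weights}

\begin{lem}\label{split}
Let $\kappa$ be admissible on $\C^{n-1}$ and let $c>0$. The weight $\kappa(x)-c|y|^2$ on $\C^{n-1}\times\C$ is solvable if and only if $\sB(\kappa)=0$.
\end{lem}

\begin{proof}
Let ${\mathscr H}=L^2(\C,e^{c|y|^2}dA)$. By \eqref{bochner}, $\|\di u/\di\bar y\|^2\ge c\|u\|^2$ on ${\mathscr H}$. So $\di/\di\bar y$ is injective and has closed range. By duality its range consists of the $a\in{\mathscr H}$ with $\int ah\,dA=0$ for all $h\in\sB(c|y|^2)$. Taking $h=1$, we see that if $0\ne F\in\sB(\kappa)$, then the closed form $F(x)\chi(y)\,d\bar y$ is not exact.

Now suppose $\sB(\kappa)=0$, and let $\alpha=\sum\alpha_kd\bar x_k+a\,d\bar y$ be closed and square integrable. For $h\in\sB(c|y|^2)$ the function $x\mapsto\int a(x,y)h(y)\,dA(y)$ lies in $L^2_\kappa$. It is holomorphic, because $\di a/\di\bar x_k=\di\alpha_k/\di\bar y$, and so it vanishes. Letting $h$ run through a countable dense set, we obtain a square integrable $u$ with $\di u/\di\bar y=a$. Pairing $\alpha_k-\di u/\di\bar x_k$ with a test function of $x$ gives a holomorphic element of ${\mathscr H}$, which must be zero. Hence $\dbar u=\alpha$.
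\end{proof}

Solvability is unaffected by adding a bounded or a pluriharmonic function to the weight. We also recall that, by the $\di\dbar$-lemma on a torus, a weight whose Levi matrix is periodic with mean $H$ differs from $H(z)$ by a sum of two such functions.

\subsection{Proof of Theorem \ref{periodic}}

All limits of translates of $Z$ are translates of $Z$, so $Z$ is uniformly reduced. Also $D_k^\pm=\bar d_k$. Theorem \ref{ordinary} thus settles every case except $\bar d_1>1=\bar d_2$. In that case, in suitable unitary coordinates, we may replace $\psi$ by $\kappa(x)-(\bar d_1-1)|y|^2$, where $\kappa$ is a Hermitian form that does not depend on $x_1$. Then $\sB(\kappa)=0$, and $Z$ is interpolating by Lemma \ref{split} and Proposition \ref{transfer}.\qed

\subsection{Proof of Theorem \ref{critical}}

The curve in (ii) is uniformly reduced. Its weight may be replaced by $\psi_\Gamma(x)-c|y|^2$, where $c>0$ and $\psi_\Gamma$ is the weight attached to $\Gamma\subset\C$. By \eqref{divide}, $\sB(\psi_\Gamma)$ is isomorphic to the space of functions in $\sB(|x|^2)$ that vanish on $\Gamma$. Lemma \ref{split} and Proposition \ref{transfer} give (ii).

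For (i), write the Weierstrass function of a lattice with cells of area $2\pi$ as $P_0=G_0/H_0$, where $G_0,H_0$ are entire and have no common zero. Since $P_0$ has degree two, $\cL\log(|G_0|^2+|H_0|^2)$ is periodic with mean $1$. We may thus arrange that $|G_0|^2+|H_0|^2\asymp e^{|x|^2}$. Divide each of $G_0$ and $H_0$ by a monic quadratic factor, obtaining entire functions $G_1$ and $H_1$, and put $P_1=G_1/H_1$. Then $P_1/P_0\to1$ at infinity, and
\[
|G_k|^2+|H_k|^2\asymp e^{|x|^2}(1+|x|^2)^{-2k},\qquad k=0,1 .
\]
Let $P_2(y)=\mu(P_0(\sqrt2\,y))$, where $\mu$ is a M\"obius map. Choose $\mu$ so that the four critical values of $P_2$ avoid the countably many critical values of $P_0$ and $P_1$. We can write $P_2=G_2/H_2$ with $|G_2|^2+|H_2|^2\asymp e^{2|y|^2}$. For $k=0,1$ define
\[
Z_k:=\{(x,y)\ ;\ P_k(x)=P_2(y)\text{ in }{\mathbb P}^1\},\qquad T_k:=G_k(x)H_2(y)-H_k(x)G_2(y).
\]

Every sequence of translates of the map $(P_k,P_2):\C^2\to{\mathbb P}^1\times{\mathbb P}^1$ has a subsequence converging locally uniformly to a translate of $(P_0,P_2)$ or $(P_1,P_2)$. All these maps are transverse to the diagonal. By compactness, in a ball of fixed radius about any of its points, $Z_k$ is a single graph with uniformly bounded second derivatives. So $Z_k$ is smooth and uniformly flat.

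The same compactness shows that the logarithm of the squared chordal distance between $P_k(x)$ and $P_2(y)$, namely
\[
\log|T_k|^2-\log(|G_k|^2+|H_k|^2)-\log(|G_2|^2+|H_2|^2),
\]
has bounded convolution with $\theta$. The weight attached to $Z_k$ is therefore
\[
\psi_k=2k\log(1+|x|^2)-|y|^2+O(1).
\]
For both curves every blow-down is $\Phi={\rm Id}$, $\Upsilon={\rm diag}(1,2)$. No nonzero entire function is square integrable on $\C$, whereas $1\in\sB(2\log(1+|x|^2))$. By Lemma \ref{split} and Proposition \ref{transfer}, $Z_0$ is interpolating and $Z_1$ is not.\qed

\subsection{Postscript: what is left of the ordinary problem}

For uniformly reduced $Z$, Theorems \ref{main} and \ref{ordinary}(i) decide ordinary interpolation except when
\[
D_1^->1\qquad\text{and}\qquad D_2^-\le1\le D_2^+ .
\]
In this range we have only the criteria of Theorems \ref{ordinary}(ii) and \ref{periodic}. By Theorem \ref{critical}, a complete answer there cannot be read off from the blow-downs, and it must contain a description of the separated uniqueness sets in one variable. We also give no criterion for hypersurfaces with $D_1^->1$ and $D_2^+\ge1$ that are not uniformly reduced. By Theorem \ref{main}, none of the hypersurfaces in these two classes is stably interpolating.

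\end{document}
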